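\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\B}{{\mathbf B}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\pnc}{{\mathbf P^n(\mathbf C)}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\mean}[1]{\left\langle #1\right\rangle}
\newcommand{\grad}{\operatorname{grad}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{rmk}[equation]{Remark}
\newenvironment{pf}{{\it Proof.}\ }{\hfill{\it Q.E.D.}\par\vskip10pt}
\title{Connections and Equality in the Second Main Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We strengthen Noguchi's second main theorem for $C^\infty$ connections.
The new inequality holds on every compact complex manifold, uniformly
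for local totally geodesic targets of all dimensions in arbitrary position.
For holomorphic projective connections it is an asymptotic equality,
which extends to degenerate curves.
In particular, Cartan's theorem becomes an equality in every dimension,
and we find the critical exponent for the number of targets that this requires.
\end{abstract}

\section{Main Results.}

Our aim is to sharpen the general second main theorem of
Noguchi \cite{n11} until it becomes an equality.
We state the inequality in (a), the equality in (b), and a more precise
form for the projective space in (c).

\medskip
{\bf (a)} Let $M$ be a compact connected complex manifold of dimension $n$.
Fix a hermitian metric on $M$, with distance $d$, and a $C^\infty$
connection $\nabla$ in the holomorphic tangent bundle $\T(M)$.
For a nonconstant holomorphic curve $f:\C\to M$ we put
$$
f^{(1)}=f',\quad f^{(j+1)}=\nabla_{f'}f^{(j)},\quad
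W_l=f^{(1)}\wedge\cdots\wedge f^{(l)},\quad W=W_n,
$$
$$
A(r)=\int_{|z|<r}\|f'\|^2\,dxdy,\qquad T(r)=\int_1^rA(t)\frac{dt}{t}.
$$
The mean of a function $u$ over $|z|=r$ is written $\mean{u}_r$.
Noguchi's hypothesis is the following.
\begin{itemize}
\item[(H)] $W\not\equiv0$, and $\log|w|$ is subharmonic, where $w$ is the
coefficient of $W$ in a local holomorphic frame of $K_M^*$.
\end{itemize}
Let $D=\sum D_i$ be a simple normal crossing divisor with
$\nabla$-totally geodesic components. Under (H), Theorem 1.1 of
\cite{n11} states that
\begin{equation}\label{nog}
T_f(r,L(D))+T_f(r,K_M)\le\sum_iN_n(r,f^*D_i)+S_f(r),
\end{equation}
where $S_f(r)=O(\log(rT(r)))$ outside a set of finite measure.

We allow many more targets. Let $\B(t)$ be the ball of radius $t$ about
$0$ in $\C^n$, and fix a sufficiently large constant $b$.
A {\it $b$-chart} is an injective holomorphic map $\phi:\B(3)\to M$ with
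$b^{-1}|v|\le\|d\phi(v)\|\le b|v|$ for all tangent vectors $v$.
If $0\le k<n$ and $\phi(\C^k\cap\B(3))$ is $\nabla$-totally geodesic,
we call $P=\phi(\C^k\cap\B(1))$ a {\it plaque} of dimension $k$.
Since $b$ is large, every point is a plaque of dimension $0$.
A plaque need not lie in a proper analytic subset of $M$.
For $Z\subset M$ we set
$$
m(r,Z)=\mean{\log^+\frac1{d(f,Z)}}_r,\qquad m(r,\emptyset)=0.
$$
Let $\bar m_k(r,q)$ be the supremum of $m(r,Z)$ over all unions $Z$
of at most $q$ plaques of dimension $k$.
Under (H), let $N(r,W)$ be the counting function of the positive measure
$dd^c\log|w|^2$, where $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

\begin{thm}\label{ineq}
Assume {\rm (H)}. There are a constant $C$ and a set $E\subset[1,\infty)$
of finite measure such that, for all $r\notin E$ and all $q\ge1$,
$$
\sum_{k=0}^{n-1}\bar m_k(r,q)+N(r,W)+T_f(r,K_M)\le C\log(qrT(r)).
$$
\end{thm}

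The targets may depend on $r$, and nothing is assumed about their mutual
position. The order $\log q$ of the error is best possible, because $q$
evenly spread points give $\bar m_0(r,q)\ge\frac1{2n}\log q-O(1)$.

Let $Z$ be a finite union of compact complex submanifolds, none containing
$f(\C)$. The order of contact $\nu_Z(z_0)$ is defined by
$d(f(z),Z)\asymp|z-z_0|^{\nu_Z(z_0)}$ near $z_0$, with $\nu_\emptyset=0$.
Let $N(r,Z)$ and $N_j(r,Z)$ be the counting functions of $\nu_Z$ and
$\min\{\nu_Z,j\}$.

\begin{cor}\label{fixed}
Assume {\rm (H)}. For $0\le k<n$ let $Z_k$ be any finite union of compact
$\nabla$-totally geodesic submanifolds of dimension $k$. Then
\begin{equation}\label{fixed1}
\sum_{k=0}^{n-1}\bigl(m(r,Z_k)+N(r,Z_k)-N_{k+1}(r,Z_k)\bigr)+T_f(r,K_M)
\le S_f(r).
\end{equation}
If $D$ is as in \eqref{nog} and $Z_k$ is the set of points on at least
$n-k$ of its components, then
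\begin{equation}\label{fixed2}
T_f(r,L(D))+T_f(r,K_M)\le\sum_{k=0}^{n-1}N_{k+1}(r,Z_k)+S_f(r).
\end{equation}
\end{cor}

Inequality \eqref{fixed2} implies \eqref{nog}. At a crossing it truncates
the multiplicities, in decreasing order, at $n,n-1,\ldots$ instead of
$n,n,\ldots$. Moreover, the lemma on logarithmic derivative in \cite{n11}
is proved for algebraic $M$, whereas our proof uses no meromorphic
function on $M$.

\medskip
{\bf (b)} We call $\nabla$ {\it projectively holomorphic} if near every
point of $M$
\begin{equation}\label{proj}
\nabla_XY=\nabla'_XY+\alpha(X)Y+\beta(Y)X,
\end{equation}
where $\nabla'$ is a local torsion-free holomorphic connection and
$\alpha,\beta$ are $C^\infty$ forms of type $(1,0)$.
The $\nabla'$ then define a holomorphic projective connection.
By a partition of unity, every holomorphic projective connection arises
in this way. We call $\nabla$ {\it projectively flat} if each $\nabla'$ can
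be taken to be the trivial connection of a holomorphic coordinate system.
This is always so when $n=1$.

By induction on $j$, replacing $\nabla$ by $\nabla'$ changes $f^{(j)}$ only
by a combination of $f^{(1)},\ldots,f^{(j-1)}$. Hence the $W_l$ are
unchanged, and so are holomorphic. The totally geodesic submanifolds are
unchanged too. The {\it rank} of $f$ is the largest $l$ with
$W_l\not\equiv0$, and $N(r,W_l)$ counts the zeros of $W_l$.

This is the natural scope of (H). Wang and Xie \cite{wx} showed that
Noguchi's positivity condition can be met for all curves exactly when $M$
has a holomorphic projective connection.

\begin{thm}\label{equal}
Let $\nabla$ be projectively holomorphic, and let $f:\C\to M$ be any
nonconstant holomorphic curve, of rank $l$.
For $r$ outside a set of finite measure and all $q\ge(rT(r))^8$,
\begin{align*}
\sum_{k=0}^{l-1}\bar m_k(r,q)+N(r,W_l)&+\frac{l+1}{n+1}T_f(r,K_M)\\
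&=O\Bigl(\log q+\sqrt{T(r)\log(rT(r))}\Bigr).
\end{align*}
If $\nabla$ is projectively flat and $l=n$, the right side is $O(\log q)$.
\end{thm}

The right side is $o(T(r))$ whenever $\log q=o(T(r))$.
Under (H) alone the equality is false (\S5, Example 1).

\medskip
{\bf (c)} On $\pnc$ far fewer targets suffice. We use the Fubini--Study
metric and its connection, normalized so that $T(r)=T_f(r,O(1))$.
Let $\hat m_k(r,q)$ be the supremum of $m(r,Z)$ over all unions $Z$ of at
most $q$ linear subspaces of dimension $k$. We put $\|W_0\|=1$.

\begin{thm}\label{cartan}
Let $f:\C\to\pnc$ be transcendental and linearly nondegenerate, and let
$\epsilon>0$. Suppose that, for large $r$,
$$
q(r)\ge\Bigl(\log\frac{T(r)}{\log r}\Bigr)^{1+\epsilon},
\qquad \log q(r)=o(T(r)).
$$
Then, outside a set of finite logarithmic measure,
\begin{gather}
\label{each}
\hat m_k(r,q(r))=\mean{\log\frac{\|W_k\|}{\|W_{k+1}\|}}_r+o(T(r)),
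\qquad 0\le k<n,\\
\label{sum}
\sum_{k=0}^{n-1}\hat m_k(r,q(r))+N(r,W)=(n+1+o(1))\,T(r).
\end{gather}
For no $n$ can $1+\epsilon$ be replaced by $1-\epsilon$.
If $f$ has finite order, the lower bound for $q(r)$ may be replaced by
$q(r)\to\infty$, with an exceptional set of logarithmic density zero.
\end{thm}

For $n=1$, \eqref{sum} is due to Yamanoi \cite{y13}, with exponent $20$ in
place of $1+\epsilon$ and an exceptional set of logarithmic density zero.
We take from him the supremum over targets, and the idea of obtaining a
lower bound from oscillation on short arcs.

For fixed targets in $\pnc$, the inequality with one proximity term for
each dimension is Eremenko's form \cite{e14} of Cartan's theorem
\cite{c33}; see also Vojta \cite{v97}.
Eremenko proved asymptotic equality for a class of curves defined by linear
differential equations, and raised the question of a Yamanoi-type equality
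for all curves. Theorem \ref{cartan} answers it.

\begin{rmk}\rm
Our targets are always totally geodesic.
For Zariski dense curves on projective surfaces, Guo, Hou and Xie
\cite{ghx} have recently treated all simple normal crossing divisors, with
truncation level one and error $o(T(r))$.
We do not prove the corresponding conjecture of Griffiths and Vojta in
higher dimensions.
\end{rmk}

\section{Totally geodesic plaques and three lemmas.}

The lemmas of this section take the place of the lemma on logarithmic
derivative. We write $\Delta(a,t)=\{|z-a|<t\}$.
The letter $C$ denotes positive constants independent of $r$, $q$ and the
plaques.

Let $1\le l\le n$, $z\in\C$ and $\tau>0$.
Let $J:\C^l\to\T(M)_{f(z)}$ be the linear map that sends the $j$-th unit
vector to $\tau^jf^{(j)}(z)$, and let $s_1\ge\cdots\ge s_l$ be its singular
values. Thus $s_{k+1}$ is the distance in operator norm from $J$ to the
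maps of rank at most $k$, and
\begin{equation}\label{prod}
s_1\cdots s_l=\tau^{l(l+1)/2}\|W_l(z)\|.
\end{equation}

\begin{lem}\label{plaque}
Let $\phi$ be a $b$-chart with $f(\Delta(z,\tau))\subset\phi(\B(2))$.
Then $s_1\le C$.
Suppose also that $\phi$ defines a plaque of dimension $k<l$, and let $y$
denote the last $n-k$ components of $\phi^{-1}\circ f$. Then
$$
s_{k+1}\le C\sup_{\Delta(z,\tau)}|y|.
$$
Here $C$ depends only on $M$, its metric, $\nabla$ and $b$.
\end{lem}

\begin{pf}
A $b$-chart maps balls of a fixed small radius into members of a fixed
finite atlas. By Cauchy's estimates and the lower bound for $d\phi$, the
Christoffel symbols $\Gamma^h_{ij}$ of $\nabla$ in the chart $\phi$, and
their derivatives up to order $n$, are bounded on $\B(2)$ independently
of $\phi$.

Put $x(\zeta)=\phi^{-1}(f(z+\tau\zeta))$ for $|\zeta|<1$.
Its covariant derivatives $x^{(j)}(0)$ correspond to $\tau^jf^{(j)}(z)$.
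They are polynomials in the ordinary derivatives of $x$ at $0$, and in the
$\Gamma^h_{ij}$ and their derivatives at $x(0)$.
Cauchy's estimates therefore give $s_1\le C$.

Let $\tilde x$ be obtained from $x$ by replacing the last $n-k$ components
by zero, and put $\delta=\sup|y|$.
The $n$-jets of $x$ and $\tilde x$ at $0$ are bounded and differ by at most
$C\delta$. Hence $|x^{(j)}(0)-\tilde x^{(j)}(0)|\le C\delta$ for $j\le l$.
The curve $\tilde x$ lies in the totally geodesic submanifold
$\C^k\cap\B(3)$, so all $\tilde x^{(j)}(0)$ lie in $\C^k$.
Thus $J$ is within $C\delta$ of a map of rank at most $k$.
\end{pf}

\begin{lem}\label{circle}
There is a set $E$ of finite measure such that $A(r)\le rT(r)^2$ for
$r\notin E$ and, with $\rho=(rT(r))^{-5}$,
$$
\sup_{|a|=r}\operatorname{diam}f(\Delta(a,5\rho))\longrightarrow0
\qquad(r\to\infty,\ r\notin E).
$$
\end{lem}

\begin{pf}
We have $A(r)=rT'(r)$ and $\int_2^\infty T'/T^2\,dr<\infty$.
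This gives the first assertion.

The holomorphic maps $g:\Delta(0,1)\to M$ with $\|g'\|\le2$ and
$\|g'(0)\|=1$ form a compact family, so their areas are at least some
$\epsilon_0>0$. We claim that $f$ has area at least $\epsilon_0$ on
$\Delta(z,s)$ whenever $\|f'(z)\|\ge2/s$.
We rescale as in Brody \cite{b78}.
Let $z_1$ maximize $(s-|\zeta-z|)\|f'(\zeta)\|$ on $\Delta(z,s)$, and put
$v=\|f'(z_1)\|$. Then $1/v\le(s-|z_1-z|)/2$.
So $g(\zeta)=f(z_1+\zeta/v)$ belongs to the above family, and the claim
follows.

For those $j\ge1$ for which it exists, define $r_j$ by
$A(r_j)=j\epsilon_0$, and add the interval $[r_j-j^{-2},r_j+j^{-2}]$ to $E$.
Let $r\notin E$ be large and put $s=\frac13(1+A(r)/\epsilon_0)^{-2}$.
The interval $[r-2s,r+2s]$ contains no $r_j$, so
$A(r+2s)-A(r-2s)<\epsilon_0$.
By the claim, $\|f'(z)\|<2/s$ for $\bigl||z|-r\bigr|\le s$.
Since $\rho/s\to0$, the lemma follows.
\end{pf}

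We enlarge $E$ by bounded intervals without further mention.
For $0<\rho\le r$, a {\it $\rho$-arc} is an arc of $|z|=r$ whose length is
between $\rho/2$ and $\rho$. The circle can be divided into at most
$4\pi r/\rho$ equal $\rho$-arcs.
We write $\mean u_I$ for the mean of $u$ over an arc $I$.

\begin{lem}\label{subh}
Let $I$ be a $\rho$-arc with midpoint $a$. Let $u\le0$ be subharmonic on
$\Delta(a,4\rho)$, $u\not\equiv-\infty$, and put
$L=\inf_{\Delta(a,\rho)}(-u)$. Then $u$ is integrable on $I$, and the
following hold with an absolute constant $C$.
\begin{enumerate}
\item[{\rm (i)}] For $0<\tau\le\rho$, the function
$u^\tau(z)=\sup_{\Delta(z,\tau)}u$ satisfies
$\mean{u^\tau-u}_I\le CL\sqrt{\tau/\rho}$.
\item[{\rm (ii)}] For measurable $X\subset\Delta(a,2\rho)$,
$\int_X|\grad u|\,dxdy\le CL\sqrt{\operatorname{area}X}$.
\end{enumerate}
\end{lem}

\begin{pf}
After a similarity we may take $a=0$ and $\rho=1$.
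By the Riesz representation on $\Delta(0,4)$, $-u$ is the sum of a
nonnegative harmonic function and the Green potential of a positive
measure $\mu$. The Green function has a positive lower bound on
$\Delta(0,1)\times\Delta(0,3)$, so $\mu(\Delta(0,3))\le CL$.

The harmonic summand and the potential of the rest of $\mu$ are
nonnegative and harmonic on $\Delta(0,3)$. Harnack's inequality then gives
$$
u(z)=h(z)+\int_{\Delta(0,3)}\log|z-\zeta|\,d\mu(\zeta),\qquad
|\grad h|\le CL\ \hbox{ on }\Delta(0,2).
$$
In particular $u$ is integrable on $I$. Since $\log(1+t)\le\sqrt t$, for
$z\in I$ we have
$$
u^\tau(z)-u(z)\le CL\tau+
\sqrt\tau\int_{\Delta(0,3)}|z-\zeta|^{-1/2}d\mu(\zeta).
$$
The mean of $|z-\zeta|^{-1/2}$ over $I$ is bounded uniformly in $\zeta$,
which proves (i). Assertion (ii) follows from
$\int_X|z-\zeta|^{-1}dxdy\le2\sqrt{\pi\operatorname{area}X}$.
\end{pf}

\section{Proof of Theorem \ref{ineq}.}

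The main estimate holds for every $C^\infty$ connection, without (H).

\begin{prop}\label{upper}
For $1\le l\le n$, $r\notin E$, $q\ge1$ and $0<\eta\le1/2$,
$$
(1-\eta)\sum_{k<l}\bar m_k(r,q)\le
\mean{\log\frac1{\|W_l\|}}_r+C\log\frac{qrT(r)}{\eta},
$$
with $C$ independent of $\eta$.
\end{prop}

\begin{pf}
We may assume that the right side is finite.
For each $k<l$ let $Z_k$ be a union of at most $q$ plaques of
dimension $k$. Divide the circle into equal $\rho$-arcs, with
$\rho=(rT(r))^{-5}$, and let $I$ be one of them, with midpoint $a$.
By Lemma \ref{circle} we may assume that $f(\Delta(a,5\rho))$ has diameter
less than $1/(4b)$.

Let $\cP_k$ consist of the given plaques $P$ of dimension $k$ with
$d(f(a),P)<1/(2b)$. The other plaques are at distance at least $1/(4b)$
from $f(I)$. Let $P\in\cP_k$ have the chart $\phi$.
A path of length less than $1/b$ that starts on $P$ lifts through $\phi$ to
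a path of length less than $1$. Hence $f(\Delta(a,5\rho))\subset\phi(\B(2))$,
and the last $n-k$ components $y_P$ of $\phi^{-1}\circ f$ satisfy
$|y_P|\le b\,d(f,P)<1$ on this disc.

Thus $u_P=\log|y_P|$ is a negative subharmonic function.
It is not identically $-\infty$, for otherwise $W_l$ would vanish on $I$
by Lemma \ref{plaque}. Put
$$
v_k=\max_{P\in\cP_k}(-u_P),\qquad
\tilde v_k=\max_{P\in\cP_k}(-u_P^\tau),
$$
where an empty maximum is $0$. On $I$ we have
$\log^+(1/d(f,Z_k))\le v_k+C$.
By Lemma \ref{subh}\,(i), with an absolute constant $C_1\ge1$,
$$
\mean{v_k-\tilde v_k}_I\le\sum_{P\in\cP_k}\mean{u_P^\tau-u_P}_I
\le C_1q\sqrt{\tau/\rho}\,\mean{v_k}_I .
$$
We choose $\tau=\rho\,\eta^2/(C_1q)^2$ and obtain
$(1-\eta)\mean{v_k}_I\le\mean{\tilde v_k}_I$.

Lemma \ref{plaque} gives $\log s_{k+1}\le C-\tilde v_k$ at each point of
$I$. (If $\cP_k$ is empty, use a $b$-chart centered at $f(a)$.)
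By \eqref{prod},
$$
\sum_{k<l}\tilde v_k\le\log\frac1{\|W_l\|}
+\frac{l(l+1)}2\log\frac1\tau+C\qquad\hbox{on }I.
$$
Therefore
\begin{equation}\label{arc}
(1-\eta)\sum_{k<l}\mean{\log^+\frac1{d(f,Z_k)}}_I
\le\mean{\log\frac1{\|W_l\|}}_I+C\log\frac{qrT(r)}\eta.
\end{equation}
Now average over the arcs and take the supremum over the $Z_k$.
\end{pf}

If $\mean{\log(1/\|W_l\|)}_r\le CT(r)$, the choice $\eta=1/T(r)$ yields
\begin{equation}\label{upper2}
\sum_{k<l}\bar m_k(r,q)\le\mean{\log\frac1{\|W_l\|}}_r+C\log(qrT(r)).
\end{equation}
Under (H) we have $dd^c\log\|W\|^2=dd^c\log|w|^2+f^*c_1(K_M)$.
Jensen's formula gives
\begin{equation}\label{jensen}
\mean{\log\frac1{\|W\|}}_r=-T_f(r,K_M)-N(r,W)+O(1)\le CT(r).
\end{equation}
Theorem \ref{ineq} follows from \eqref{upper2} and \eqref{jensen}.

\medskip
{\it Proof of Corollary \ref{fixed}.}
Since $W\not\equiv0$, no $Z_k$ contains $f(\C)$.
If $b$ is large enough, each $Z_k$ is a finite union of plaques.
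So \eqref{fixed1} follows from Theorem \ref{ineq} once we know that
$dd^c\log|w|^2$ has mass at least
$$
\nu=\sum_{k=0}^{n-1}\bigl(\nu_{Z_k}(z_0)-k-1\bigr)^+
$$
at each point $z_0$.

For $z$ near $z_0$ take $l=n$ and $\tau=|z-z_0|$.
Lemma \ref{plaque} gives $s_{k+1}=O(\tau^{\nu_{Z_k}(z_0)})$.
Also $s_{k+1}=O(\tau^{k+1})$, because all columns of $J$ after the $k$-th
are of that size. By \eqref{prod}, $\|W(z)\|=O(|z-z_0|^\nu)$.
Since $\log|w|$ is subharmonic, this gives the required mass.

Now let $Z_k$ be defined by $D$. It is a finite union of transversal
intersections of $n-k$ components, and these are totally geodesic.
Where $D=\{x_1\cdots x_h=0\}$ in local coordinates, the distance to
$Z_{n-j}$, $j\le h$, is comparable to the $j$-th smallest of
$|x_1|,\ldots,|x_h|$. Hence the proximity function of $D$ is
$\sum_km(r,Z_k)+O(1)$, and $\nu_{Z_{n-j}}$ is the $j$-th largest of the
multiplicities of the $f^*D_i$.
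The first main theorem now turns \eqref{fixed1} into \eqref{fixed2}.
\hfill{\it Q.E.D.}

\section{Geometric proof of the reverse inequality.}

The targets will be osculating subspaces of the curve.
For a holomorphic map $G$ from a plane domain to $\C^{n+1}\setminus\{0\}$
we use the notions of the theory of associated curves \cite{w43}:
$$
G_j=G\wedge\partial_zG\wedge\cdots\wedge\partial_z^jG,\qquad
|G_{-1}|=1,\qquad
\kappa_j=\frac{|G_{j-1}||G_{j+1}|}{|G_j|^2}.
$$
The $\kappa_j$ depend only on the curve $[G]$ in $\pnc$, and
$$
\kappa_0\cdots\kappa_k=\frac{|G_{k+1}|}{|G||G_k|}.
$$
Where $G_k(z)\ne0$, it defines a subspace $V_k(z)\subset\C^{n+1}$ and a
linear subspace $\Lambda_k(z)\subset\pnc$ of dimension $k$.
In the next two statements $d$ is the Fubini--Study distance, and $C$
depends only on $n$.

\begin{lem}\label{frenet}
If $\gamma$ is a piecewise smooth path from $z_0$ to $z$ on which
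$G_{k+1}\ne0$, then
$$
d([G(z)],\Lambda_k(z_0))\le C\prod_{j=0}^k\int_\gamma\kappa_j\,|d\zeta|.
$$
\end{lem}

\begin{pf}
Orthonormalize $G,\ldots,\partial_z^{k+1}G$ to $e_0,\ldots,e_{k+1}$, and
let a dot denote the derivative by arc length along $\gamma$.
For $j\le k$ we have $\dot e_j\in V_{j+1}$.
Differentiating $\partial_z^jG\equiv(|G_j|/|G_{j-1}|)e_j$ mod $V_{j-1}$,
we find $\dot e_j\equiv c_je_{j+1}$ mod $V_j$, with $|c_j|=\kappa_j$.

Let $\xi$ be a linear form of norm $1$ that vanishes on $V_k(z_0)$, and put
$y_j=(\sum_{i\le j}|\xi(e_i)|^2)^{1/2}$.
The matrix of inner products $(\dot e_i,e_h)$ is skew-hermitian, so
$$
\bigl|(y_j^2)^{\textstyle\cdot}\bigr|
=\bigl|2\operatorname{Re}\bigl(c_j\,\xi(e_{j+1})\overline{\xi(e_j)}\bigr)\bigr|
\le2\kappa_jy_jy_{j+1}\qquad(j\le k).
$$
As $y_j(z_0)=0$, it follows that
$\sup_\gamma y_j\le\sup_\gamma y_{j+1}\cdot\int_\gamma\kappa_j|d\zeta|$.
Since $y_{k+1}\le1$, the product in the lemma bounds
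$y_0(z)=|\xi(G(z))|/|G(z)|$.
The supremum of $y_0(z)$ over $\xi$ is comparable to the distance in
question.
\end{pf}

\begin{prop}\label{lower}
Let $I$ be a $\rho$-arc with midpoint $a$.
Let $G:\Delta(a,5\rho)\to\C^{n+1}\setminus\{0\}$ be holomorphic, with
$|G|\le1$ and $G_l\not\equiv0$.
For every integer $p\ge1$ there are $z_1,\ldots,z_p\in\Delta(a,2\rho)$ with
$G_l(z_i)\ne0$ such that, for $0\le k<l$,
$$
\mean{\max_i\log\frac1{d([G],\Lambda_k(z_i))}}_I\ge
\mean{\log\frac{|G||G_k|}{|G_{k+1}|}}_I-(k+1)\log\rho-C-\frac{CL}{\sqrt p},
$$
where
$$
0\le L\le C+\frac{l(l+1)}2\log\frac1\rho+\mean{\log\frac1{|G_l|}}_I.
$$
\end{prop}

\begin{pf}
The substitution $z\mapsto\rho z$ multiplies $G_j$ by $\rho^{j(j+1)/2}$.
So we may assume that $\rho=1$ and that $I$ lies on $|z|=r$ with $r\ge1$.
By Cauchy's estimates there is $C_0=C_0(n)$ such that $|G_j|\le C_0$ and
$|G_l|\le C_0|G_j|$ on $\Delta(a,4)$ for $0\le j\le l$. Put
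$$
L=\mean{\log\frac{C_0^2}{|G_l|}}_I,\qquad
\Phi=\sum_{j<l}|\grad\log\kappa_j|.
$$
Let $X$ be the union of the arcs $(t/r)I$ with $r\le t\le r+1/p$.
It lies in $\Delta(a,2)$ and has area at most $2/p$.
Lemma \ref{subh}\,(ii), applied to the functions $\log(|G_j|/C_0)$, gives
$$
\int_X\Phi\,dxdy\le CL/\sqrt p.
$$
Hence there is $r'\in(r,r+1/p)$ such that $I'=(r'/r)I$ contains no zero of
$G_l$ and $\int_{I'}\Phi\,|d\zeta|\le CL\sqrt p$.
Divide $I'$ into $p$ equal arcs $I_i'$, and choose $z_i\in I'_i$.

Given $z\in I$, take $i$ with $r'z/r\in I_i'$.
Let $\gamma_z$ run from $z_i$ to $r'z/r$ along $I'_i$, and then radially
to $z$. Its length is at most $3$, and for all but finitely many $z$ it
avoids the zeros of $G_l$. On $\gamma_z$ we have
$$
\log\kappa_j\le\log\kappa_j(z)+\int_{\gamma_z}|\grad\log\kappa_j|\,|d\zeta|.
$$
By Lemma \ref{frenet},
$$
\log d([G(z)],\Lambda_k(z_i))\le C+\sum_{j\le k}\log\kappa_j(z)
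+\int_{\gamma_z}\Phi\,|d\zeta|.
$$
The mean of the last term over $z\in I$ is at most
$$
\frac1p\int_{I'}\Phi\,|d\zeta|+2\int_X\Phi\,dxdy\le CL/\sqrt p.
$$
This proves the proposition.
\end{pf}

Proposition \ref{lower} will settle the projectively flat case.
In the remaining case we show that all the terms in Theorem \ref{equal}
are small. The argument adapts to entire curves the familiar use of
rational curves to prove the vanishing of curvature; cf.\ \cite{bm16}.
Put
$$
\omega(r)=\sqrt{T(r)\log(rT(r))}.
$$
Since $T(r)\ge A(1)\log r$, we have $\omega(r)=O(T(r))$.

\begin{lem}\label{tractor}
Let $\nabla$ be projectively holomorphic and let $f$ have rank $l$.
For $r\notin E$,
$$
\mean{\log\frac1{\|W_l\|}}_r
=-\frac{l+1}{n+1}T_f(r,K_M)-N(r,W_l)+O(\omega(r)).
$$
If $\nabla$ is not projectively flat, then also $-T_f(r,K_M)\le C\omega(r)$.
\end{lem}

\begin{pf}
For $n=1$ this is \eqref{jensen}, so let $n\ge2$.
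We use the classical Cartan--Thomas construction; see \cite[\S3]{beg94},
and \cite{ko80} for the holomorphic setting.
To a local $(n+1)$-th root $Q$ of $K_M$ it assigns canonically an exact
sequence of holomorphic bundles
$$
0\longrightarrow Q\longrightarrow\cT\longrightarrow\T(M)\otimes Q
\longrightarrow0
$$
and a holomorphic connection $\mathcal D$ in $\cT$.
Each $\nabla'$ in \eqref{proj} splits the sequence, and in this splitting
\begin{equation}\label{thomas}
\mathcal D_X(t,Y)=(\nabla'_Xt-\mathsf P(X,Y),\ \nabla'_XY+X\otimes t),
\end{equation}
where $\mathsf P$ is the projective Schouten tensor of $\nabla'$.
The curvature $\mathcal R$ of $\mathcal D$ vanishes identically if and only
if $\nabla$ is projectively flat.

The local bundles $\cT$ patch together up to roots of unity.
So $\operatorname{End}\cT$ and $\mathcal R$ are globally defined, and we can
choose compatible hermitian metrics $\|\cdot\|$ in the $\cT$.
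Since $f^*K_M$ has a root on $\C$, we obtain bundles
$f^*Q\subset f^*\cT$ on $\C$.

Parallel sections identify $f^*\cT$ with $\C\times\C^{n+1}$.
Let $|\cdot|$ be the constant norm that agrees with $\|\cdot\|$ at $0$, and
let $\ell(z)$ be the length of $f$ along $[0,z]$.
By the compactness of $M$ and Gronwall's inequality, the two norms at $z$
differ by a factor of at most $e^{C\ell(z)}$.
The same holds in each tensor bundle of $f^*\cT$.

We estimate $\ell$. Put $R=re^{1/A(r)}$.
By the Schwarz inequality and integration by parts, for $r\notin E$,
\begin{align*}
\mean\ell_r&\le C+\int_1^r\sqrt{A'(t)/t}\,dt\\
&\le C+\Bigl(\int_1^rA'(t)\log\frac Rt\,dt\Bigr)^{1/2}
\Bigl(\int_1^r\frac{dt}{t\log(R/t)}\Bigr)^{1/2}\\
&\le C+\sqrt{(T(r)+1)\log(1+A(r)\log r)}\le C\omega(r).
\end{align*}

Let $F$ be a holomorphic section of $f^*Q$ without zeros, regarded as a map
$\C\to\C^{n+1}$. Jensen's formula gives
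\begin{equation}\label{F}
\mean{\log\|F\|}_r=-\frac1{n+1}T_f(r,K_M)+O(1).
\end{equation}
By \eqref{thomas} and induction, the wedge product $F_j$ is the image of
$W_j\otimes F^{\otimes(j+1)}$ under the inclusion
$\bigwedge^j\T(M)\otimes Q^{j+1}\subset\bigwedge^{j+1}\cT$.
Thus $\|F_l\|\asymp\|F\|^{l+1}\|W_l\|$, $F_l\not\equiv0$ and
$F_{l+1}\equiv0$.
It follows that $F$ spans a subspace of dimension $l+1$, and that $F_l$ is
a constant vector times an entire function with the same zeros as $W_l$.
Hence
$$
\mean{\log\|F_l\|}_r=\mean{\log|F_l|}_r+O(\omega(r))=N(r,W_l)+O(\omega(r)).
$$
Together with \eqref{F}, this proves the first assertion.

Suppose that $\mathcal R\not\equiv0$, and let $h\ge0$ be the least order of
vanishing of $\mathcal R$ at a point of $f(\C)$.
The Taylor terms of degree $h$ define a bounded holomorphic section
$\Theta\not\equiv0$ of
$f^*\bigl((\T(M)^*)^{\otimes(h+2)}\otimes\operatorname{End}\cT\bigr)$.
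Since $\T(M)^*\subset\cT^*\otimes Q$, we can write
$\Theta=\Theta_1\otimes F^{\otimes(h+2)}$, where $\Theta_1$ is a
holomorphic section of a tensor bundle of $f^*\cT$. Then
$$
(h+2)\log\|F\|\le C+C\ell-\log|\Theta_1|.
$$
The means of the subharmonic function $\log|\Theta_1|$ are bounded below
for $r\ge1$. By \eqref{F}, $-T_f(r,K_M)\le C\omega(r)$.
\end{pf}

{\it Proof of Theorem \ref{equal}.}
Put $\mu(r)=\mean{\log(1/\|W_l\|)}_r$.
Lemma \ref{tractor} gives $\mu(r)\le CT(r)$, so \eqref{upper2} applies.
In view of Lemma \ref{tractor} and \eqref{jensen}, it remains to prove
$$
\sum_{k<l}\bar m_k(r,q)\ge\mu(r)-C\omega(r),
$$
with $C$ in place of $C\omega(r)$ in the projectively flat case.
If $\nabla$ is not projectively flat, then $\mu(r)\le C\omega(r)$ by
Lemma \ref{tractor}, and the inequality holds because $\bar m_k\ge0$.

Let $\nabla$ be projectively flat. Divide $|z|=r$ into equal $\rho$-arcs,
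with $\rho=(rT(r))^{-5}$, and let $I$ be one of them, with midpoint $a$.
Since $M$ is compact and $b$ is large, there is a holomorphic embedding
$\phi:\B(4)\to M$ with $\phi(0)=f(a)$ that has the derivative bounds of a
$b$-chart and in which $\nabla'$ is trivial.
By Lemma \ref{circle}, $x=\phi^{-1}\circ f$ maps $\Delta(a,5\rho)$ into
$\B(1/4)$.

Apply Proposition \ref{lower} to $G=\frac12(1,x)$, with
$p=\lceil T(r)^2\rceil$. Here $|G|\asymp1$ and $|G_l|\asymp\|W_l\|$,
uniformly in $I$ and $r$.
Let $P_{k,i}$ be the image under $\phi$ of the unit ball about $x(z_i)$ in
the affine subspace $\Lambda_k(z_i)\cap\C^n$. It is a plaque, and
$$
d(f(z),P_{k,i})\le C\,d([G(z)],\Lambda_k(z_i))\qquad(z\in I).
$$
Taken over all the arcs, these plaques number at most
$4\pi rp/\rho\le(rT(r))^8$ in each dimension.

The average of $L$ over the arcs is at most
$C\log(1/\rho)+\mu(r)\le CT(r)$, so the terms $CL/\sqrt p$ contribute
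$O(1)$. Also $\log\rho\le0$, and
$$
\sum_{k<l}\log\frac{|G||G_k|}{|G_{k+1}|}=\log\frac{|G|^{l+1}}{|G_l|}
=\log\frac1{\|W_l\|}+O(1).
$$
Summing over $k$ and averaging over the arcs, we obtain
$\sum_{k<l}\bar m_k(r,q)\ge\mu(r)-C$.
\hfill{\it Q.E.D.}

\section{Holomorphic curves into $\pnc$.}

In affine coordinates the Fubini--Study connection has the Christoffel
symbols
$$
\Gamma^h_{ij}=-\frac{\delta^h_i\bar x_j+\delta^h_j\bar x_i}{1+|x|^2}.
$$
It is therefore projectively flat.
Let $F$ be a reduced representation of $f$, and define $F_k$ as in \S4.
By unitary invariance and a computation at the origin, $\|W_k\|$ is a
constant multiple of $|F_k|/|F|^{k+1}$.
In particular, (H) holds for linearly nondegenerate $f$. Put
$$
\mu_k(r)=\mean{\log\frac{|F||F_k|}{|F_{k+1}|}}_r
=\mean{\log\frac{\|W_k\|}{\|W_{k+1}\|}}_r+O(1).
$$
Then $\sum_k\mu_k(r)=(n+1)T(r)-N(r,W)+O(1)$.

\medskip
{\it Proof of Theorem \ref{cartan}.}
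Since $f$ is transcendental, $\log r=o(T(r))$.
Every linear subspace is a union of a bounded number of plaques.
So Theorem \ref{ineq} gives
\begin{equation}\label{pnupper}
\sum_k\hat m_k(r,q(r))\le\sum_k\mu_k(r)+o(T(r))\qquad(r\notin E).
\end{equation}
To obtain \eqref{each} and \eqref{sum}, it is therefore enough to prove
$\hat m_k(r,q(r))\ge\mu_k(r)-o(T(r))$ for each $k$.

Let $\lambda\ge1$, $q\ge63\lambda$, $R=r(1+1/\lambda)$ and
$\rho=r/(5\lambda)$.
Take a holomorphic function $H$ on $\Delta(0,R)$ whose real part is the
Poisson integral of $\log|F|$, and put $G=e^{-H}F$. Then $|G|\le1$ and
$$
\mean{\log\frac1{|G_n|}}_r=(n+1)\mean{\log|F|}_R-\mean{\log|F_n|}_r
\le(n+1)T(R)+C.
$$
Divide $|z|=r$ into at most $20\pi\lambda<63\lambda$ equal $\rho$-arcs.
On each of them apply Proposition \ref{lower}, with $l=n$ and
$p=\lfloor q/(63\lambda)\rfloor$. Averaging, we get for all $r\ge2$
\begin{equation}\label{pnlower}
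\hat m_k(r,q)\ge\mu_k(r)-C\log r
-C\sqrt{\frac\lambda q}\,\Bigl(T\Bigl(r+\frac r\lambda\Bigr)
+\log\lambda\Bigr).
\end{equation}

The function $\psi(t)=\log(T(e^t)/t)$ is continuous, nondecreasing and
unbounded. By Borel's lemma,
$\psi(t+\psi(t)^{-1-\epsilon/2})\le\psi(t)+1$ outside a set of finite
measure. Take $\lambda=\psi(\log r)^{1+\epsilon/2}$.
Then $T(r+r/\lambda)\le2eT(r)$ outside a set of finite logarithmic measure,
$\log\lambda=o(T(r))$, and $\lambda/q(r)\to0$.
So \eqref{pnlower} gives the required bound.

If $f$ has finite order, take $\lambda=1$. We have
$$
\int_2^r\log\frac{T(2t)}{T(t)}\,\frac{dt}t
\le\log2\cdot\log T(2r)+O(1)=O(\log r).
$$
Since $q(r)\to\infty$, the set where $T(2r)>q(r)^{1/4}T(r)$ has logarithmic
density zero. Outside it, \eqref{pnlower} again gives the required bound.

The assertion about the exponent is proved in Example 2 below.
\hfill{\it Q.E.D.}

\medskip
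{\it Example 1.} We show that (H) alone does not imply equality.
Let $f(z)=(1:e^z:e^{2z})$. It lies on the conic $y=x^2$, and
$T(r)=2r/\pi+O(1)$.
Take a $C^\infty$ function $\chi$ with compact support in
$\{|x|,|y|<1\}$ that equals $1$ on $U=\{|x|,|y|<1/2\}$.
Define $\nabla$ by adding to the Fubini--Study connection the tensor
$$
\chi\cdot\overline{(y-x^2)}\;dx\otimes dx\otimes\frac{\partial}{\partial y}
$$
and its image under the involution $\iota$ that reverses the homogeneous
coordinates. Both tensors vanish on the conic, so $W$ is unchanged.
Hence (H) holds, and equality would require $\bar m_0+\bar m_1\sim3T(r)$.

A totally geodesic graph $y=y(x)$ in $U$ satisfies
$y''=-\overline{(y-x^2)}$. Both sides must be constant, which forces
$y-x^2=-2$. This is impossible in $U$.
So a plaque $P$ of dimension $1$ that meets $U$ lies in a line $x=c$ with
$|c|<1/2$. For $\operatorname{Re}z\le-2$ we then have
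$d(f(z),(c,c^2))\le C\,d(f(z),P)$.
The symmetric statement holds in $\iota(U)$ for $\operatorname{Re}z\ge2$.

On $|\operatorname{Re}z|\le3$ the norm $\|W\|$ is bounded below, so by
\eqref{arc} the arcs in this strip contribute $O(\log(qr))$. Thus
$\bar m_1(r,q)\le\bar m_0(r,2q)+O(\log(qr))$ for $r\notin E$.
Since $\|f'\|\asymp e^{-|\operatorname{Re}z|}$, \eqref{upper2} with $l=1$
gives
$$
\bar m_0(r,q)+\bar m_1(r,q)\le2T(r)+O(\log(qr))\qquad(r\notin E).
$$

\medskip
{\it Example 2.} Let $0<\epsilon<1$. We construct an entire function for
which $(\log T(r))^{1-\epsilon}$ targets are too few. Put
$$
f(z)=\int_0^z\exp\Bigl(-\sum_{j\ge1}(\zeta/4^j)^{p_j}\Bigr)d\zeta,
$$
where the integers $p_1<p_2<\cdots$ are chosen successively and large.

Fix $j$, and write $s=4^j$ and $p=p_j$.
Let $\varphi$ be the same integral with only the terms of index less
than $j$. The letter $K$ denotes constants that depend only on
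$j,p_1,\ldots,p_{j-1}$.
The later exponents are taken so large that the sum of the terms of index
greater than $j$ has modulus at most $1/p$ on $|z|\le3s$.

Let $2s\le r\le3s$ and $t=(r/s)^p$.
Since $|f'|\le Ke^t$ on $|z|\le r$, we have $T(r)\le2t$ and
$\log T(r)\le2p$ if $p$ is large.
The set $\Omega=\{\theta;\ \cos p\theta\ge1/2\}$ consists of $p$ arcs and
has measure $1/3$ for $d\theta/2\pi$.
On each of these arcs $|f'(re^{i\theta})|\le Ke^{-t/2}$.
So there is a set $Z'$ of $p$ points with
$d(f(re^{i\theta}),Z')\le Ke^{-t/2}$ for $\theta\in\Omega$.
On the other hand, for $\theta\in\Omega$,
$$
|f(re^{i\theta})-\varphi(se^{i\theta})|\le\frac Kp
+K\int_0^s(v/s)^p\,dv+K\int_s^\infty e^{-(v/s)^p/2}\,dv\le\frac Kp .
$$
Since $\varphi'$ has no zeros, $\theta\mapsto\varphi(se^{i\theta})$ is an
immersion. Hence, for any set $Z$ of at most $q$ points, the
$\theta\in\Omega$ with $d(f(re^{i\theta}),Z)\le1/p$ form a set of measure
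at most $Kq/p$.

Let $q\le(\log T(r))^{1-\epsilon}\le(2p)^{1-\epsilon}$, and let $p$ be
large. On a set of measure at least $1/4$, adding $Z'$ to $Z$ raises
$\log^+(1/d(f,Z))$ from at most $\log p$ to at least $t/2-K$. Therefore
$$
\hat m_0(r,q)\le\hat m_0(r,q+p)-t/9.
$$
We may assume $q+p\le t$ and $r\le t$. Then Theorem \ref{ineq} gives
$\hat m_0(r,q+p)\le2T(r)+C\log t$ for $r\notin E$.
As $N(r,W)=0$, we conclude that
$$
\hat m_0(r,q)+N(r,W)\le\Bigl(2-\frac1{20}\Bigr)T(r)
$$
for all large $r\notin E$ in $\bigcup_j[2\cdot4^j,3\cdot4^j]$.
This set has positive logarithmic density.

For $n>1$, compose $f$ with the Veronese embedding into $\pnc$.
This multiplies $T(r)$ by $n$, up to $O(1)$. It changes $\mu_0$ and
$\hat m_0$ only by $O(1)$, as one sees by moving each target point to a
nearest point of the Veronese curve. So \eqref{each} fails for $k=0$.

\medskip
{\it Problems.} (i) Can the term $\sqrt{T(r)\log(rT(r))}$ in
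Theorem \ref{equal} be reduced?

(ii) Let $h$ be a positive increasing function with
$\int^\infty dx/h(x)=\infty$. Is there always a transcendental linearly
nondegenerate curve for which \eqref{sum}, with $q(r)=h(\log T(r))$, fails
on a set of infinite logarithmic measure?

\begin{thebibliography}{99}
\setlength{\itemsep}{-2pt}
\bibitem{beg94}
Bailey, T. N., Eastwood, M. G. and Gover, A. R.,
Thomas's structure bundle for conformal, projective and related structures,
Rocky Mountain J. Math.\ {\bf 24} (1994), 1191--1217.
\bibitem{bm16}
Biswas, I. and McKay, B.,
Holomorphic Cartan geometries and rational curves,
Complex Manifolds {\bf 3} (2016), 145--168.
\bibitem{b78}
Brody, R., Compact manifolds and hyperbolicity,
Trans.\ Amer.\ Math.\ Soc.\ {\bf 235} (1978), 213--219.
\bibitem{c33}
Cartan, H., Sur les z\'eros des combinaisons lin\'eaires de $p$ fonctions
holomorphes donn\'ees, Mathematica {\bf 7} (1933), 5--31.
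\bibitem{e14}
Eremenko, A., On the Second Main Theorem of Cartan,
Ann.\ Acad.\ Sci.\ Fenn.\ Math.\ {\bf 39} (2014), 859--871.
\bibitem{ghx}
Guo, B., Hou, L. and Xie, S.-Y.,
A sharp second main theorem for entire curves on surfaces,
preprint, arXiv:2612.40979.
\bibitem{ko80}
Kobayashi, S. and Ochiai, T.,
Holomorphic projective structures on compact complex surfaces,
Math.\ Ann.\ {\bf 249} (1980), 75--94.
\bibitem{n11}
Noguchi, J., Connections and the second main theorem for holomorphic curves,
J. Math.\ Sci.\ Univ.\ Tokyo {\bf 18} (2011), 155--180.
\bibitem{v97}
Vojta, P., On Cartan's theorem and Cartan's conjecture,
Amer.\ J. Math.\ {\bf 119} (1997), 1--17.
\bibitem{wx}
Wang, P. and Xie, S.-Y.,
Wronskian curvature positivity is equivalent to the existence of a
holomorphic projective connection, preprint, arXiv:2607.11021.
\bibitem{w43}
Weyl, H., Meromorphic Functions and Analytic Curves,
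Ann.\ of Math.\ Studies {\bf 12}, Princeton Univ.\ Press, 1943.
\bibitem{y13}
Yamanoi, K., Zeros of higher derivatives of meromorphic functions in the
complex plane, Proc.\ London Math.\ Soc.\ {\bf 106} (2013), 703--780.
\end{thebibliography}
\end{document}
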